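\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Det}{\mathcal{D}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

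\begin{document}
\title[Absolutely continuous invariant measures on $\PP^k$]{Open Sets of Holomorphic Endomorphisms with Absolutely Continuous Invariant Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rees \cite{Re} proved that the rational maps of the Riemann sphere which preserve an absolutely continuous probability measure form a set of positive Lebesgue measure. We prove the corresponding statement for holomorphic endomorphisms of $\PP^k$, for every $k\geq 3$ and infinitely many degrees. The set of maps that we obtain is open, which in dimension one would contradict the density of hyperbolicity. Each of these maps has a trapping region around a line which carries finitely many ergodic absolutely continuous invariant probability measures, and almost every point of the region is generic for one of them.
\end{abstract}
\maketitle

\section{Overview}

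Let $\Hol_n(\PP^k)$ be the space of holomorphic endomorphisms of $\PP^k=\PP^k(\C)$ of algebraic degree $n\geq 2$. It is a Zariski open subset of a projective space, and so it carries a Lebesgue measure class. By an \emph{acip} of $f\in\Hol_n(\PP^k)$ we mean an $f$-invariant probability measure which is absolutely continuous with respect to the volume of $\PP^k$.

Jakobson \cite{Ja} showed that real quadratic maps have absolutely continuous invariant probability measures for a set of parameters of positive measure. The complex counterpart of his theorem is the following.

\begin{theorem}[Rees, '86]
For every $n\geq2$, there is a subset of $\Hol_n(\PP^1)$ of positive measure whose elements have an ergodic invariant probability measure equivalent to area.
\end{theorem}

This paper is concerned with the existence problem that these results raise in several variables.

\begin{question}\label{question}
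Let $k\geq2$. Is there a set of positive measure in some $\Hol_n(\PP^k)$ whose elements have an acip?
\end{question}

We know of no earlier answer for any $k\geq2$. The standard examples of acips come from Latt\`es maps and from products of one-dimensional maps, and these form null sets of parameters. The measure of maximal entropy is absolutely continuous only for Latt\`es maps, by Berteloot and Dupont \cite{BD}. The proofs of Jakobson and Rees exclude parameters so as to control finitely many critical orbits. For $k\geq2$ the critical set is a hypersurface, and it meets each of its forward images for every parameter.

The closest results on $\PP^k$ concern the size of attracting sets. Daurat \cite{Da} showed that non-pluripolar attracting sets are abundant in $\PP^2$. Using blenders, which Dujardin \cite{Du} had applied to bifurcations, Taflin \cite{Ta} found open sets of endomorphisms of $\PP^2$ having a proper attracting set with nonempty interior. These results do not describe the orbit of almost every point. In real dynamics, persistent acips are known for Viana maps \cite{Vi}, for fat solenoids \cite{Ts1,AGT}, and for Tsujii's virtually expanding maps \cite{Ts2}. The first two classes have a uniformly expanding direction, and the third consists of covering maps. Our maps have critical points in the trapping region, and we have no uniformly expanding cone field at our disposal.

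Write points of $\PP^k$ as $[Z:W]$ with $Z\in\C^2$ and $W\in\C^{k-1}$, and let $U=\{|W|<|Z|\}$. This is a neighborhood of the line $\{W=0\}$.

\begin{theorem}\label{main}
Fix $k\geq3$. There is an integer $m$ such that for every sufficiently large $d$ there is a nonempty open set $\mathcal O\subseteq\Hol_{md}(\PP^k)$ with the following properties. Every $f\in\mathcal O$ satisfies $f(\overline U)\subseteq U$, and:
\begin{enumerate}[\upshape A)]
\item $U$ carries at least one, and only finitely many, ergodic acips of $f$.
\item For Lebesgue almost every $x\in U$, the measures $\frac1n\sum_{i<n}\delta_{f^i(x)}$ converge to one of these acips.
\item Each of them has one positive and $k-1$ negative Lyapunov exponents, and $U$ does not meet the Fatou set.
\end{enumerate}
\end{theorem}

\begin{corollary}
The answer to Question \ref{question} is yes for every $k\geq3$.
\end{corollary}

\begin{remark}
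A hyperbolic rational map has no acip, so no such open set is expected when $k=1$. Unlike the measures of Rees, ours are not equivalent to volume on the whole space. Our construction does not apply when $k=2$, and that case is left open.
\end{remark}

\begin{remark}
Theorem \ref{main} is deduced in Section \ref{secconsequences} from three results, whose proofs borrow the following ideas.
\begin{itemize}
\item Theorem \ref{thmframes} constructs the maps. It uses peak sections and uniform transversality in the manner of Donaldson \cite{Do}.
\item Theorem \ref{thmrecurrence} bounds the recurrence to the critical set. We bound the number of bad inverse branches by an area count, and sort orbits by their most remote bad stretch. For rational maps, arguments of this kind go back to Lyubich \cite{Ly} and Denker and Urba\'nski \cite{DU}; see also \cite[Section 10]{Si}. Hyperbolicity is obtained by averaging over preimages in \cite{ACS}, and the times selected in Lemma \ref{lemcomparison} are a two-sided form of the hyperbolic times of \cite{ABV}.
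\item Theorem \ref{thmLY} is a localized version of Tsujii's inequality for virtually expanding maps \cite{Ts2}. We give a direct proof.
\end{itemize}
\end{remark}

\section{Notation and fundamental definitions}

Fix $k\geq3$. For a large integer $d$, put
\[
\beta=\frac1{(4k+6)(k+6)},\qquad \eps=\frac{\beta}{1000},\qquad \La=\sqrt d,\qquad b=\La^{-\beta}.
\]
Let $U_r=\{|W|<r|Z|\}$, so that $U=U_1$, and let $\pi[Z:W]=[Z]\in\PP^1$. Tangent vectors in $\ker d\pi$ are called \emph{vertical}. Distances, volumes and norms of derivatives refer to the Fubini--Study metrics. We write $\DD_r$ for the disc $\{|t|<r\}$ in $\C$.

For a unit vector $Z=(Z_0,Z_1)$, let $Z^\perp=(-\overline Z_1,\overline Z_0)$. If $S$ is a homogeneous polynomial on $\C^2$, possibly vector valued, then $\|S\|$ is the maximum of $|S|$ on the unit sphere. When $Z$ is understood, we write
\[
S(\zeta)=S(Z+\zeta Z^\perp/\La),
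\]
and we denote by $S'(Z)$ and $S''(Z)$ the first two derivatives of this function at $\zeta=0$. For a polynomial in $(Z,W)$, the prime denotes the same derivative with $W$ held fixed. In conditions involving absolute values, points are represented by vectors with $|Z|=1$.

Let $M(Z)$ be the $(k-1)\times(k-2)$ matrix whose nonzero entries are
\[
M_{11}=Z_0^3+Z_1^3,\quad M_{21}=Z_0^2Z_1,\quad M_{ii}=Z_0+Z_1,\quad M_{i+1,i}=Z_0\quad(2\leq i\leq k-2).
\]
Its top and bottom maximal minors have no common zero in $\PP^1$, so its rank is always $k-2$. For $a=[Z]$, let $\ee(a)\in\C^{k-1}$ be a unit vector orthogonal to the image of $M(Z)$. The line $\C\ee(a)$ depends smoothly on $a$.

Given homogeneous polynomial maps $F_0,n_1,\dots,n_{k-2},G:\C^2\to\C^{k+1}$ with
\[
\deg n_1=md+2,\qquad \deg G=md-k-1,
\]
and all the others of degree $md$, define
\begin{align}
\Det&=\det(F_0,F_0',n_1,\dots,n_{k-2},G),\notag\\
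F(Z,W)&=F_0(Z)+b\sum_{i,l}W_l\,M_{li}\Big(\frac{\partial}{md}\Big)n_i(Z)+b^2\det(M(Z),W)\,G(Z).\label{model}
\end{align}
Here $M_{li}(\partial/md)$ is the differential operator obtained by substituting $(md)^{-1}\partial/\partial Z_j$ for $Z_j$. Thus $F$ is a homogeneous polynomial map of degree $md$. By Euler's identity, $\Det$ is the restriction to the unit sphere of a homogeneous polynomial.

\begin{definition}\label{defframe}
These data form a \emph{$K_0$-frame} if $\|F_0\|,\|n_i\|,\|G\|\leq K_0$ and the following conditions hold. We write $F_0=(F_0^h,F_0^v)\in\C^2\oplus\C^{k-1}$.
\begin{enumerate}[(F1)]
\item $|F_0^h|\geq1/K_0$ and $|F_0^v|\leq|F_0^h|/3$ on $\PP^1$.
\item $\big|\det\big(F_0,F_0',n_1,\dots,n_{k-2},(0,\ee([F_0^h]))\big)\big|\geq1/K_0$ on $\PP^1$.
\item $|\Det|+|\Det'|\geq1/K_0$ on $\PP^1$.
\item If $y\in\PP^k$, if $\ell$ is a unit linear form on $\C^{k+1}$ vanishing on $y$, and if $b^{k+6}\leq r\leq\theta$, then
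\[
\vol\{x\in U_2:\dist([F(x)],y)\leq r,\ |\ell(F'(x))|\leq\theta\}\leq K_0r^{2k}\theta^2.
\]
\item If $y\in\PP^k$ and $r\geq b$, then
\[
\area\{a\in\PP^1:\dist([F_0(a)],y)\leq r,\ |\Det(a)|\leq\sqrt r\}\leq K_0r^{2k+1}.
\]
\end{enumerate}
A map $f\in\Hol_{md}(\PP^k)$ is \emph{subordinate} to the frame if it has a homogeneous lift $\widetilde F$ with $|\widetilde F-F|<1/\La$ on $\{|Z|=1,\ |W|\leq20\}$.
\end{definition}

The maps subordinate to a frame form a nonempty open set, because lifts of endomorphisms are dense among homogeneous polynomial maps. Such a map sends $U$ close to the long curve $[F_0]$. It contracts the direction $\ee$ by $O(b^2)$ and the other vertical directions by about $b$. Condition (F2) keeps $\ee$ the most contracted direction under iteration. Conditions (F4) and (F5) say that the curve is well spread out.

The letter $K$ denotes constants which depend only on $k$, $m$ and $K_0$, and which may change from line to line. The same dependence is understood in $O(\cdot)$ and $\asymp$. We always take $d$ large in terms of $k$, $m$ and $K_0$. Constants which depend on $f$ are written $C_f$.

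\section{Statement of Key Theorems}

\begin{theorem}\label{thmframes}
There exist $m$ and $K_0$ such that a $K_0$-frame exists for every sufficiently large $d$.
\end{theorem}

From now until the end of Section \ref{secLY}, the map $f$ is subordinate to a $K_0$-frame. We will see in Lemma \ref{lemlocal} that
\begin{equation}\label{basic}
f(U_{10})\subseteq U_{1/2}\qquad\text{and}\qquad\|{\wedge^2}Df\|\leq K\La b\ \text{ on }U_{10}.
\end{equation}
Define the normalized Jacobian $\Delta$ and the \emph{depth} $\varrho$ by
\[
\Delta=\frac{|\det Df|}{\La b^k},\qquad \varrho=\Big(1+\frac{\ln(1/\Delta)}{\ln\La}\Big)\one_{\{\Delta\leq\sqrt b\}}.
\]

\begin{theorem}\label{thmrecurrence}
For almost every $x\in U$,
\begin{equation}\label{exponent}
\liminf_{n\to\infty}\frac1n\ln\|Df^n(x)\|\geq(1-4\eps)\ln\La.
\end{equation}
For every continuous probability density $h$ with compact support in $U$,
\begin{equation}\label{recurrence}
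\limsup_{n\to\infty}\frac1n\sum_{i<n}\int(\varrho\circ f^i)\,h\,d\vol\leq\frac K{\ln\La}.
\end{equation}
\end{theorem}

Let $L$ be the Perron--Frobenius operator of volume,
\[
Lg(y)=\sum_{f(x)=y}\frac{g(x)}{|\det Df(x)|^2},
\]
where critical points are omitted from the sum. Fix a smooth nondecreasing function $\chi$ which equals $0$ on $[0,1/2]$ and $1$ on $[1,\infty)$. Put $\delta_0=\sqrt b$ and $\delta_r=\La^{-r}$ for $r\geq1$, and let
\[
\chi_0=\chi(\Delta/\delta_0),\qquad \chi_r=\chi(\Delta/\delta_r)-\chi(\Delta/\delta_{r-1})\quad(r\geq1).
\]
These functions form a partition of unity off the critical set, and $\varrho\geq r$ wherever $\chi_r>0$. We use the Sobolev norm $\|g\|_{H^1}^2=\|g\|_2^2+\|\nabla g\|_2^2$.

\begin{theorem}\label{thmLY}
For every $g\in C_c^\infty(U)$,
\begin{align}
\|L(\chi_0g)\|_{H^1}&\leq b\|g\|_{H^1}+C_f\|g\|_1,\label{LY0}\\
\|L(\chi_rg)\|_{H^1}&\leq\La^{Kr}\|g\|_{H^1}\qquad(r\geq1).\label{LYr}
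\end{align}
\end{theorem}

\section{Consequences of the Key Theorems}\label{secconsequences}

\begin{proposition}\label{propgoodpart}
Let $h\in C_c^\infty(U)$ be a probability density. There are functions $0\leq g_n\leq L^nh$ such that
\[
\limsup_{n\to\infty}\|g_n\|_{H^1}\leq2C_f,\qquad \liminf_{n\to\infty}\frac1n\sum_{i<n}\int g_i\geq\frac9{10},
\]
where $C_f$ is the constant in \eqref{LY0}.
\end{proposition}

\begin{proof}
Choose an integer $K_2$, independent of $d$, such that $b^{K_2r/2}\La^{Kr}\leq8^{-r}$ for $r\geq1$, with $K$ as in \eqref{LYr}. We split $L^nh$ according to a counter $s\geq0$, which rises near the critical set and falls elsewhere. Put
\[
s\star0=\max(s-1,0),\qquad s\star r=s+K_2r\quad(r\geq1).
\]
Let $g_{0,0}=h$, let $g_{0,s}=0$ for $s>0$, and define
\[
g_{n+1,s'}=\sum_{s\star r=s'}L(\chi_rg_{n,s}).
\]
These sums are finite, so $g_{n,s}\in C_c^\infty(U)$. Moreover $\sum_sg_{n,s}=L^nh$ almost everywhere. We take $g_n=g_{n,0}$.

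By Theorem \ref{thmLY}, the numbers $Y_n=\sum_sb^{s/2}\|g_{n,s}\|_{H^1}$ satisfy
\[
Y_{n+1}\leq(\sqrt b+1/7)Y_n+C_f\leq Y_n/2+C_f.
\]
This gives the first assertion. Next, let $X_n=\sum_ss\int g_{n,s}$. Since $\sum_rr\chi_r\leq\varrho$ and $1-\chi_0\leq\varrho$,
\[
X_{n+1}-X_n\leq K_2\int\varrho\,L^nh-\sum_{s>0}\int\chi_0g_{n,s}
\leq(K_2+1)\int\varrho\,L^nh-\Big(1-\int g_n\Big).
\]
Sum over $n$, and use $X_0=0\leq X_n$ and \eqref{recurrence}. The lower limit in the second assertion is then at least $1-K/\ln\La\geq9/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal O$ be the set of maps subordinate to a frame given by Theorem \ref{thmframes}, and fix $f\in\mathcal O$.

Let $h$ be as in Proposition \ref{propgoodpart}. Along a subsequence, the measures $\frac1n\sum_{i<n}L^ih\,d\vol$ converge to an invariant probability measure $\mu$ carried by $U$, and the functions $\frac1n\sum_{i<n}g_i$ converge weakly in $L^2$ to a function $g^h\geq0$. We have
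\begin{equation}\label{gh}
g^h\,d\vol\leq\mu,\qquad \int g^h\geq9/10,\qquad \|g^h\|_2\leq2C_f.
\end{equation}
Let $\mu_{ac}\geq g^h\,d\vol$ be the absolutely continuous part of $\mu$. Preimages of null sets are null, so $f_*\mu_{ac}$ is absolutely continuous. It is dominated by $\mu$, hence by $\mu_{ac}$, and it has the same mass as $\mu_{ac}$. Thus $\mu_{ac}$ is invariant and nonzero, and $U$ carries an acip.

Countable convex combinations of acips are acips. So there is an acip $\mu_*$ on $U$ whose density is positive on a set $S$ of maximal volume, and every acip on $U$ is carried by $S$. In particular, every $g^h$ vanishes almost everywhere outside $S$.

Suppose that $X\subseteq U$ has positive volume and that almost every point of $X$ stays in $X$. By the Lebesgue density theorem, we can choose $h$ with $\int_Xh\geq9/10$. Then $\int_{U\setminus X}L^nh\leq1/10$ for all $n$, and \eqref{gh} gives $\int_Xg^h\geq8/10$. Therefore
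\begin{equation}\label{invariantsets}
\vol(X\cap S)\geq(0.4/C_f)^2.
\end{equation}
Applied to $\mu_*$-invariant subsets of $S$, this shows that $\mu_*$ has finitely many ergodic components. These are all the ergodic acips on $U$, which proves (A). The set of points which never enter $S$ is forward invariant and disjoint from $S$, so it is null by \eqref{invariantsets}. Now (B) follows from Birkhoff's theorem.

Finally, \eqref{exponent} shows that the iterates are not normal on any open subset of $U$, and that the top exponent of each acip satisfies $\lambda_1\geq(1-4\eps)\ln\La$. By \eqref{basic}, $\lambda_2\leq\ln K-(\beta-4\eps)\ln\La<0$. This proves (C).
\end{proof}

\section{Preliminaries from Complex Analysis}

\begin{lemma}\label{lempoly}
Let $S$ and $T$ be homogeneous polynomials on $\C^2$ of degrees $n,n'\leq Kd$.
\begin{enumerate}[\upshape(a)]
\item On bounded sets of $\zeta$, the function $S(\zeta)$ and its derivatives are $O(\|S\|)$. The functions $|S|$ and $|S'|$ are $K\La\|S\|$-Lipschitz on $\PP^1$.
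\item If $|n-md|\leq K$, then $(md)^{-1}\partial S/\partial Z_j=\overline Z_jS+O(\|S\|/\La)$ on the unit sphere.
\item $nST'-n'S'T$ is the restriction of a homogeneous polynomial of degree $n+n'-2$.
\item Suppose that $S$ is scalar, $\|S\|\leq K$ and $|S|+|S'|\geq1/K$. Then the zeros of $S$ are simple and $1/(K\La)$-separated. If $T$ vanishes at all of them, then $\|T/S\|\leq K\|T\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity, $|S(\zeta)|\leq\|S\|(1+|\zeta|^2/d)^{n/2}$, and Cauchy's estimates give (a). We have $dS(Z)=nS$ and $dS(Z^\perp)=\La S'$. Expressing $\partial/\partial Z_j$ in the basis $(Z,Z^\perp)$ gives (b). The same formulas show that the expression in (c) is $\La^{-1}$ times the Jacobian determinant of $(S,T)$.

For (d), the inverse function theorem and (a) give the separation. They also give $|S|\geq\min(1,\La\rho)/K$, where $\rho$ is the distance to the zeros. On the other hand, $|T|\leq K\|T\|\min(1,\La\rho)$.
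\end{proof}

The \emph{chart at} $a=[Z]\in\PP^1$ is the map
\[
(z,w)\mapsto[Z+zZ^\perp:w],\qquad w=u+t\,\ee(a),\quad u\perp\ee(a),\quad t\in\C.
\]
We also use the coordinate $\zeta=\La z$. On bounded sets of $(z,w)$, the Euclidean metric is comparable to the Fubini--Study metric.

\begin{lemma}\label{lemlocal}
In the chart at $a=[Z]$, for $|\zeta|\leq2$ and $|w|\leq15$,
\begin{equation}\label{localform}
\widetilde F=F_0(\zeta)+b\,\mathbf n(\zeta)M(Z)^*u+b^2c\,t\,G(\zeta)+O(1/\La),
\end{equation}
where $\mathbf n=(n_1,\dots,n_{k-2})$ and $c=\det(M(Z),\ee(a))$. Moreover, on $U_{10}$:
\begin{enumerate}[\upshape(a)]
\item The first and second derivatives of $f$ with respect to $(\zeta,w)$ are $O(1)$, and those involving $w$ are $O(b)$. In particular \eqref{basic} holds, $\|Df\|\leq K_1\La$ for some constant $K_1\geq1$, and the second derivatives with respect to $(z,w)$ are $O(\La^2)$.
\item For $|\zeta|\leq1$ we have $\Delta\asymp|\Jac|$, where $\Jac=\Det(\zeta)+O(b)$ is holomorphic. The function $\Delta$ is $K\La$-Lipschitz.
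\item Let $y\in U$ satisfy $|z|\leq1$ in some chart, and let $\eta$ be a unit covector which is constant in that chart. If $b^{k+6}\leq r\leq\min(\theta,\sqrt b)$, then
\[
\vol\{x\in U_2:\dist(f(x),y)\leq r,\ \|\eta\circ Df(x)\|\leq\theta\La\}\leq Kr^{2k}\theta^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lempoly}(b), the middle term of \eqref{model} is $b\,\mathbf nM^*W+O(1/\La)$. On the stated domain, $M$ varies by $O(1/\La)$. Since $M(Z)^*\ee(a)=0$ and $\det(M(Z),u)=0$, we obtain \eqref{localform}. The error is holomorphic, so its derivatives are also $O(1/\La)$. Together with (F1), this gives (a).

Both $M(Z)^*|_{\ee(a)^\perp}$ and $c$ are bounded and have bounded inverses. Hence
\[
\det(\widetilde F,\partial_\zeta\widetilde F,\partial_u\widetilde F,\partial_t\widetilde F)=c'b^k(\Det(\zeta)+O(b))
\]
for a constant $c'$ with $|c'|\asymp1$. To get $|\det Df|$, one multiplies the absolute value of this determinant by $\La\,(|(1,z,w)|/|\widetilde F|)^{k+1}$. This gives (b).

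For (c), the affine function $\eta(\cdot-y)$ equals $\ell/\ell_0$, where $\ell$ and $\ell_0$ are linear forms of norm $\asymp1$ and $\ell$ vanishes on $y$. Let $x$ belong to the set in question. Differentiating $\ell(\widetilde F)/\ell_0(\widetilde F)$ in the chart at $\pi(x)$ gives $|\ell(F'(x))|\leq K\theta$. Also $\dist([F(x)],y)\leq Kr$. Now apply (F4).
\end{proof}

We also need the following case of the mean value inequality for holomorphic curves \cite[Lemma 4.3.1]{MS}.

\begin{lemma}\label{lemarea}
Let $\xi:\DD_{2r}\to\C^k\setminus\{0\}$ be holomorphic, and let $A=\int_{\DD_{2r}}\nabla^2\ln|\xi|$, which is a constant multiple of the area of the curve $[\xi]$ in $\PP^{k-1}$. If $A\leq1/K$, then $[\xi](\DD_r)$ has diameter at most $K\sqrt A$.
\end{lemma}

\section{Inverse Branches of Stable Discs}

\begin{definition}
A \emph{stable disc} consists of a chart and a holomorphic map $\gamma:\DD_4\to U_{10}$ of the form $t\mapsto(\zeta_\gamma(t),u_\gamma(t),t)$ in that chart, with
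\[
|\zeta_\gamma|\leq\sqrt b,\qquad |u_\gamma-u_\gamma(0)|\leq\sqrt b,\qquad |u_\gamma(0)|\leq2.
\]
It is \emph{flat} if $\zeta_\gamma=0$ and $u_\gamma$ is constant. We identify $\gamma$ with its image, and write $\int_\gamma g=\int_{\DD_4}g\circ\gamma$.
\end{definition}

By Fubini's theorem, every $g\geq0$ which vanishes outside $U$ satisfies
\begin{equation}\label{fubini}
\int g\,d\vol\leq K\sup_{\gamma\text{ flat}}\int_\gamma g.
\end{equation}
Put $N=\La^2b^{2k-4}$. The next lemma shows that this is the volume expansion of $f$ transverse to stable discs, even at critical points.

\begin{lemma}\label{lempullback}
Let $\gamma$ be a stable disc. There are finitely many stable discs $\gamma_i$, called its \emph{children}, with the following properties. They lie in charts at $b/(2\La)$-separated points $a_i$, they satisfy $|\zeta_{\gamma_i}|\leq b$, and:
\begin{enumerate}[\upshape(a)]
\item They cover $U\cap f^{-1}(\gamma)$. Also $f\circ\gamma_i=\gamma\circ\phi_i$, where $\phi_i:\DD_4\to\DD_1$ is holomorphic and nonconstant, and its image has diameter at most $Kb^2$.
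\item $|\det Df|^2\asymp N|d\phi_i/dt|^2$ along $\gamma_i$.
\item If $x\in\gamma_i$ and $\xi$ is a covector at $f(x)$ which annihilates the tangent line of $\gamma$, then $\|\xi\circ Df(x)\|\geq b\|\xi\|/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In its chart, $\gamma$ is the zero set of $H=(z-\zeta_\gamma(t)/\La,\ u-u_\gamma(t))$. Let $x\in U\cap f^{-1}(\gamma)$ and $a=\pi(x)$, and write $x=(0,u_0,t_0)$ in the chart at $a$. By \eqref{localform}, on the region $|\zeta|\leq b$, $|u-u_0|\leq3$, $|t|\leq5$ we have
\begin{equation}\label{Hf}
b^{-1}H\circ f=\mathsf L(\zeta/b,\,u-u_0)+O(b).
\end{equation}
Here $\mathsf L$ is the linear map which sends $(\alpha,v)$ to the image under $dH$ of the tangent vector at $[F_0(a)]$ represented by $\alpha F_0'+\mathbf nM^*v$. The kernel of $dH$ at that point makes an angle $O(\sqrt b)$ with the direction $\ee([F_0^h(a)])$. So by (F2), both $\mathsf L$ and $\mathsf L^{-1}$ are $O(1)$.

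By Cauchy's estimates, the error in \eqref{Hf} has derivative $O(b)$ with respect to $(\zeta/b,u)$ on a smaller region. Hence for each $t$, the map $H\circ f$ has exactly one zero in the region. This zero depends holomorphically on $t$ and satisfies $(\zeta/b,u-u_0)=O(b)$. We obtain a stable disc through $x$. It contains every point of $U\cap f^{-1}(\gamma)$ whose projection is within $b/(2\La)$ of $a$.

Choose a maximal family of points $x$ with $b/(2\La)$-separated projections, and let the children be the corresponding discs. Along a child, $\zeta$, $bu$ and $b^2t$ vary by $O(b^2)$, which gives the bound on the diameter. The map $\phi_i$ is nonconstant because $f$ is finite. This proves (a).

Along a child,
\[
\partial(H\circ f)/\partial(z,u)=(\mathsf L+O(b))\operatorname{diag}(\La,b,\dots,b).
\]
This matrix represents the map induced by $Df$ between the normal spaces of $\gamma_i$ and $\gamma$. Statements (b) and (c) follow.
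\end{proof}

By (a), (b) and the change of variables formula, every $g\geq0$ which vanishes outside $U$ satisfies
\begin{equation}\label{transfer}
\int_\gamma Lg\leq\frac KN\sum_i\int_{\gamma_i}g.
\end{equation}
Call a child \emph{degenerate} if $\Delta\leq\sqrt b$ at some point of it.

\begin{lemma}\label{lemcount}
Let $B$ be a disc of radius $b$ centered in $\DD_1$. Consider the children of $\gamma$ with $\phi_i(0)\in B$.
\begin{enumerate}[\upshape(a)]
\item There are at most $KNb^2$ of them, and at most $KNb^3$ are degenerate.
\item If $\theta\geq b$ and $\eta$ is a unit covector which is constant in the chart of $\gamma$, then at most $KNb^2\theta^2$ of them contain a point where $\|\eta\circ Df\|\leq\theta\La$.
\end{enumerate}
In particular, $\gamma$ has at most $KN$ children, of which at most $KNb$ are degenerate.
\end{lemma}

\begin{proof}
The sets $V_i=\{x\in U:\dist(\pi(x),a_i)<b/(4\La)\}$ are disjoint and have volume $\asymp b^2/\La^2$. By Lemma \ref{lemlocal}, the functions $f$, $\partial_\zeta f$ and $\Jac$ vary by $O(b)$ on $V_i\cup\gamma_i$. So $f(V_i)$ lies within $Kb$ of the point $y\in\gamma$ given by the center of $B$. For the children counted in (b), we have $\|\eta\circ Df\|\leq K\theta\La$ on $V_i$. By Lemma \ref{lemlocal}(c), their number is at most
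\[
K(\La^2/b^2)\,b^{2k}\theta^2=KNb^2\theta^2.
\]
Taking $\theta=K$ gives the first bound in (a). For a degenerate child, $|\Det|\leq K\sqrt b$ on $\pi(V_i)$, and (F5) with $r=Kb$ gives the second bound.
\end{proof}

A \emph{marking} of $\gamma$ is a nowhere vanishing holomorphic field $\xi(t)$ of covectors along $\gamma$ which annihilate its tangent lines. Using the components of $\xi$ in the chart of $\gamma$, put
\[
A(\gamma)=\int_{\DD_2}\nabla^2\ln|\xi|.
\]
The integrand is nonnegative. By Lemma \ref{lempullback}(c), each child inherits the marking $\xi_i=(\xi\circ\phi_i)\circ Df$. Call the child \emph{good} if $\|\xi_i\|\geq\La^{1-\eps}\|\xi\circ\phi_i\|$ on all of $\DD_4$, and \emph{bad} otherwise.

Lemma \ref{lemcount}(b) shows that few children are bad where the direction of $\xi$ is nearly constant. The area $A$ controls the number of places where this direction turns.

\begin{lemma}\label{lembad}
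Put $s=\beta/(4k+2)$ and $\sigma=\min(\eps,\beta s/4)$. For every marked stable disc,
\begin{equation}\label{drift}
\sum_{\gamma_i\text{ good}}(1+A(\gamma_i))^s+\La^\sigma\sum_{\gamma_i\text{ bad}}(1+A(\gamma_i))^s\leq KN(1+A(\gamma))^s.
\end{equation}
\end{lemma}

\begin{proof}
Write $A=A(\gamma)$ and $A_i=A(\gamma_i)$. We estimate $A_i$ by integrating by parts against a fixed cutoff function which equals $1$ on $\DD_2$ and is supported in $\DD_3$.

For a good child, the vertical components of $\xi_i$ are $O(b|\xi\circ\phi_i|)$. So $\ln|\xi_i|$ differs by $O(1)$ from the harmonic function $\ln|\xi_i(\partial_z)|$, and
\begin{equation}\label{goodarea}
A_i\leq K.
\end{equation}
For every child, $\ln|\xi_i|$ differs from $\ln|\xi\circ\phi_i|$ by at most $2\ln\La$. Hence
\begin{equation}\label{childarea}
A_i\leq\nu_i\int_{\phi_i(\DD_3)}\nabla^2\ln|\xi|+K\ln\La,
\end{equation}
where $\nu_i$ is the largest number of preimages of a point under $\phi_i|_{\DD_3}$. We always have $\nu_i\leq(md)^k$, the topological degree of $f$. Along a nondegenerate child, $\Delta$ varies by a bounded factor, by Lemma \ref{lemlocal}(b). The same is then true of $|d\phi_i/dt|$, by Lemma \ref{lempullback}(b). In that case $\phi_i$ is injective on discs of radius $1/K$ centered in $\DD_3$, and $\nu_i\leq K$.

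Cover $\DD_1$ by $O(b^{-2})$ discs $B$ of radius $b$ such that the concentric discs $4B$ lie in $\DD_2$ and have bounded overlap. Assign each child to a disc $B$ containing $\phi_i(0)$. Then $\phi_i(\DD_4)\subseteq2B$. Call $B$ \emph{heavy} if $\int_{4B}\nabla^2\ln|\xi|>bA$. There are at most $K/b$ heavy discs.

By Lemma \ref{lemcount}(a), at most $KNb$ children are degenerate or are assigned to a heavy disc. For these, \eqref{childarea} gives $1+A_i\leq\La^{2k+1}(1+A)$. Since $b\La^{(2k+1)s+\sigma}\leq1$, they contribute at most $KN(1+A)^s$ to \eqref{drift}.

For all the remaining children,
\[
A_i\leq KbA+K\ln\La.
\]
If $A\geq b^{-1/2}$, this gives $1+A_i\leq b^{1/4}(1+A)$. There are at most $KN$ children and $b^{s/4}\La^\sigma\leq1$, so \eqref{drift} follows.

Suppose instead that $A<b^{-1/2}$. If $B$ is not heavy, Lemma \ref{lemarea} shows that $[\xi]$ stays within $Kb^{1/4}\leq\La^{-\eps}$ of a constant on $2B$. By Lemma \ref{lemcount}(b), at most $KN\La^{-2\eps}$ of the remaining children are bad. Each of them has $A_i\leq K\ln\La$, so they contribute at most $KN$. The good ones contribute at most $KN$ by \eqref{goodarea}.
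\end{proof}

For $j\geq1$, let
\[
\Bad_j=\{x\in U:\|d(\pi\circ f^j)(x)\|<\La^{(1-4\eps)j}\},
\]
and define $\Bad_j^+$ in the same way with $2\La^{(1-4\eps)j}$ on the right.

\begin{proposition}\label{propvolume}
Let $S_n(x)$ be the number of $i\in[0,n)$ with $\Delta(f^i(x))\leq\sqrt b$. For $n,T\geq0$, $j\geq1$ and $\delta\leq b$,
\begin{align}
\int_Ub^{-S_n}\,d\vol&\leq K^{n+1},\label{frequency}\\
\vol(U\cap f^{-T}\{\Delta\leq\delta\})&\leq K^{T+1}\delta^2,\label{volcritical}\\
\vol(U\cap f^{-T}\Bad_j^+)&\leq K^{T+j}\La^{-\sigma\eps j}.\label{volbad}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{transfer} and Lemma \ref{lemcount}, every stable disc satisfies
\begin{equation}\label{marginal}
\int_\gamma L^T\one_U\leq K^{T+1}.
\end{equation}
The total weight of the children of a disc is still at most $KN$ if degenerate children are given weight $1/b$. Together with \eqref{fubini}, this proves \eqref{frequency}.

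Suppose that $x\in U$ and $\Delta(x)\leq\delta$. In the chart at $\pi(x)$ we have $|\Det(0)|\leq Kb$. By (F3), for each $w$ the map $\zeta\mapsto\Jac(\zeta,w)$ is injective on $\{|\zeta|\leq1/K\}$, with derivative of size $\asymp1$. So $(\Jac,u,t)$ are coordinates there. The discs on which $\Jac$ and $u$ are constant, with $|\Jac|\leq K\delta$ and $|u|\leq2$, satisfy $|\zeta|\leq Kb$ and are therefore stable discs. By \eqref{marginal}, the integral of $L^T\one_U$ over $\{\Delta\leq\delta,\ |\zeta|\leq1/K\}$ is at most $K^{T+1}\delta^2/\La^2$. The set $U\cap\{\Delta\leq\delta\}$ is covered by $K\La^2$ such regions. This proves \eqref{volcritical}.

Finally, mark a flat disc by $dz$, so that $A=0$. By Lemma \ref{lembad}, at most $(KN)^j\La^{-\sigma\eps j}$ of its descendants of generation $j$ are reached through $\eps j$ or more bad steps. Along each of the others, Lemma \ref{lempullback}(c) gives
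\[
\|d(\pi\circ f^j)\|\geq K^{-1}\La^{(1-\eps)j}\La^{-2\eps j}\geq2\La^{(1-4\eps)j},
\]
so they do not meet $\Bad_j^+$. Apply \eqref{fubini} to $L^j(\one_{\Bad_j^+}L^T\one_U)$, then \eqref{transfer} $j$ times, and then \eqref{marginal}. The result is \eqref{volbad}.
\end{proof}

\section{Proof of Theorem \ref{thmrecurrence}}

Inequality \eqref{exponent} follows from \eqref{volbad} with $T=0$ and the Borel--Cantelli lemma. For \eqref{recurrence}, we must replace the factor $K^T$ in \eqref{volcritical} by a bound which is uniform in time.

Fix $h$, let $\pr=h\,d\vol$, and write $x_i=f^i(x)$. For $J\geq1$, let
\[
\Good(n,J)=\{x\in U:x_{n-j}\notin\Bad_j\text{ for all }J\leq j\leq n\}.
\]
The following lemma shows that on this set, only the last $2J$ iterates cause any loss.

\begin{lemma}\label{lemcomparison}
There are numbers $H_n\to1$, depending on $h$, with the following property. Let $n\geq3J$ and $0\leq j<J$. Let $E,E^+\subseteq U$ be Borel sets such that $E^+$ contains every point of $U$ within distance $b^{(J-j)/2}$ of $E$. Then
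\[
\pr\big(\Good(n,J)\cap\{x_{n-j}\in E\}\big)\leq H_n\La^KK^JV,\qquad V:=\max_{T\leq2J}\vol(U\cap f^{-T}E^+).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a time.}
Fix $x\in\Good(n,J)$. For $0\leq i\leq n$, regard $\xi_i=d(\pi\circ f^{n-i})(x_i)$ as a covector. These covectors are nonzero, and $\|\xi_n\|\asymp1$. Put
\[
\lambda_i=\|\xi_i\|/\|\xi_{i+1}\|,\qquad \kappa_i=\ln(K_1\La/\lambda_i)\geq0.
\]
By the definition of $\Good(n,J)$,
\begin{equation}\label{windows}
\sum_{n-l\leq i<n}\kappa_i\leq5\eps l\ln\La\qquad(J\leq l\leq n).
\end{equation}
Put $\eps'=30\eps$. We claim that there is an integer $\tau\in(n-2J,n-J]$ such that
\begin{equation}\label{pliss}
\sum_{i\in I}\kappa_i\leq\eps'|I|\ln\La\quad\text{for all integer intervals $I\subseteq[0,n)$ containing }\tau.
\end{equation}
If $|I|\geq J$, this follows from \eqref{windows} with $l=\min(3|I|,n)$, whatever $\tau$ is. Suppose that each candidate $\tau$ lies in a shorter interval violating \eqref{pliss}. These intervals lie in $[n-3J,n)$, and a subfamily with overlap at most two covers the $J$ candidates. Then $\sum_{n-3J\leq i<n}\kappa_i>15\eps J\ln\La$, contrary to \eqref{windows}. This proves the claim.

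At each $x_i$, take a unitary affine chart of $\PP^k$ centered at $x_i$, with coordinates $(\alpha,s)\in\C\times\C^{k-1}$ such that $d\alpha=\xi_i/\|\xi_i\|$ at the origin. In these charts,
\[
Df(x_i)=\begin{pmatrix}\lambda_i&0\\ C_i&B_i\end{pmatrix},\qquad |C_i|\leq K_1\La,\qquad \|B_i\|\leq\frac{\|{\wedge^2}Df\|}{\lambda_i}\leq Kb\,e^{\kappa_i}.
\]
The second derivatives of $f$ are $O(\La^2)$ on the ball of radius $1/(K\La)$. On vertical unit vectors, $|\xi_\tau|\leq Kb\|\xi_\tau\|/\lambda_\tau$. Hence
\begin{equation}\label{vertical}
\text{the angle between $\ker\xi_\tau$ and $\ker d\pi$ is at most }\La^{-0.9}.
\end{equation}

\emph{Step 2: a curve through $x_\tau$.}
Fix finitely many charts $(z,w)$ whose parts $\{|z|\leq1/2\}$ cover $\overline U$. In one of them, choose a coordinate vector $v$ at $x$ with $|\xi_0(v)|\geq\|\xi_0\|/K$. Put $v_i=Df^i(x)v$ and $\omega_i=|v_i|/|d\alpha(v_i)|$. The triangular form gives
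\[
\omega_0\leq K,\qquad \omega_{i+1}\leq e^{\kappa_i}+\La^{-1}e^{2\kappa_i}\omega_i.
\]
Iterating and using \eqref{pliss}, we get $\omega_{\tau-i}\leq K\La^{2\eps'(i+2)}$ for $0\leq i\leq\tau$. For $i\geq1$ it follows that
\begin{equation}\label{backward}
\frac{|v_{\tau-i}|}{|v_\tau|}\leq\frac{\omega_{\tau-i}}{\lambda_{\tau-i}\cdots\lambda_{\tau-1}}\leq\La^{-0.9i}.
\end{equation}
For $c\in\C$ with $|c|\leq1/\La$, write $f^i(x+cv/|v_\tau|)=cv_i/|v_\tau|+R_i(c)$ in the chart at $x_i$. Then
\[
|R_{\tau-i}(c)|\leq\La^{0.5-1.8i}|c|^2\qquad(0\leq i\leq\tau).
\]
Indeed, this holds for $i=\tau$ by \eqref{backward}. If it holds for $i+1$, then Taylor's formula and \eqref{backward} give
\[
|R_{\tau-i}(c)|\leq\big(K_1\La\cdot\La^{0.5}+K\La^2\big)\La^{-1.8(i+1)}|c|^2\leq\La^{0.5-1.8i}|c|^2.
\]

Let $D_x=\{x+cv/|v_\tau|:|c|\leq\La^{-2}\}$ and $\Gamma=f^\tau(D_x)$. The derivative of the parametrization of $\Gamma$ by $c$ is within $K\La^{-1.5}$ of $v_\tau/|v_\tau|$. Since $\omega_\tau\leq K\La^{4\eps'}$, statement \eqref{vertical} shows that
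\begin{equation}\label{secants}
\text{the tangents and secants of $\Gamma$ make an angle $\geq\La^{-0.1}$ with $\ker d\pi$}.
\end{equation}

\emph{Step 3: a contracted hypersurface through $x_\tau$.}
Let $T=n-\tau\in[J,2J)$, $y=x_\tau$ and $g=\pi\circ f^T$. In this step we count time from $\tau$. We look for orbits $P_i=(\alpha_i,s_i)$, $0\leq i\leq T$, with prescribed $s_0=s$ and $\alpha_T=c$. Let $Q_i=(Q_i^\alpha,Q_i^s)$ be the nonlinear part of $f$, evaluated at $P_i$. The orbit equations are equivalent to
\begin{equation}\label{fixedpoint}
\begin{split}
\alpha_i&=\frac{c}{\lambda_i\cdots\lambda_{T-1}}-\sum_{i\leq l<T}\frac{Q_l^\alpha}{\lambda_i\cdots\lambda_l},\\
s_i&=B_{i-1}\cdots B_0s+\sum_{l<i}B_{i-1}\cdots B_{l+1}(C_l\alpha_l+Q_l^s).
\end{split}
\end{equation}
If $c=0$ and $|Q_l|\leq\rho b^l$ for all $l$, then by \eqref{pliss} these formulas give
\begin{align*}
|\alpha_i|&\leq\rho(b\La^{\eps'})^i,\\
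|s_i|&\leq(Kb\La^{\eps'})^i|s|+i(Kb\La^{2\eps'})^i\,\La\rho/b\leq b^{i/2}(|s|+\La^2\rho).
\end{align*}
Use the norm $\|P\|=\max_ib^{-i/2}|P_i|$. On the ball $\|P\|\leq3\La^{-6}$ we have
\[
|Q_l(P)-Q_l(\widetilde P)|\leq K\La^{-4}b^l\|P-\widetilde P\|.
\]
So for $|s|\leq\La^{-6}$ and $c$ sufficiently small, \eqref{fixedpoint} defines a contraction of this ball. Its fixed point is holomorphic in $(s,c)$. For $c=0$ it satisfies $\|P\|\leq2|s|$ and $|\alpha_0|\leq K\La^2|s|^2$.

In the last chart, $\{\alpha=0\}$ is the fiber of $\pi$ through $x_n$, because this fiber lies in a projective hyperplane. Thus the graph $\widehat\Sigma_y=\{(\alpha_0(s,0),s):|s|<\La^{-6}\}$ lies in the level set $\{g=g(y)\}$. Let $\Sigma_y$ be its part over $|s|<\La^{-7}$. If $x_{n-j}\in E$, the bound on $\|P\|$ gives
\begin{equation}\label{inclusion}
\Sigma_y\subseteq U\cap f^{-(T-j)}E^+.
\end{equation}

Let $\psi=\partial_\alpha(\alpha\circ f^T)$. Differentiating $\alpha\circ f^T(\alpha_0(s,c),s)=c$ with respect to $c$ shows that $\psi$ has no zero on $\widehat\Sigma_y$. There we have $\|dg\|\asymp|\psi|\leq K(K_1\La)^T$. So $\ln(K(K_1\La)^T/|\psi|)$ is a nonnegative pluriharmonic function of $s$. By \eqref{pliss}, its value at $0$ is at most $T\ln\La$. By Harnack's inequality, it varies by at most $KT\La^{-1}\ln\La\leq T$ on $\{|s|<\La^{-7}\}$. Hence
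\begin{equation}\label{distortion}
\|dg\|\leq K^T\|dg(y)\|\quad\text{on }\Sigma_y.
\end{equation}

\emph{Step 4: comparison of measures.}
Divide $\Good(n,J)\cap\{x_{n-j}\in E\}$ into at most $KJ$ Borel sets, on each of which $\tau$, the initial chart and $v$ are constant. Let $X$ be one of them. Fix $x\in X$, and let $Y=f^\tau(X\cap D_x)\subseteq\Gamma$. Step 3 applies at every point of $Y$, with the same function $g$.

If $y,y'\in Y$ are distinct and $g(y)=g(y')$, then $\Sigma_y\cap\Sigma_{y'}=\emptyset$. To see this, note that $\widehat\Sigma_y$ is open in the level set, since $dg\neq0$ on it, and is closed in the ball of radius $\La^{-6}/2$ about $y$. If the connected set $\Sigma_{y'}$ met $\Sigma_y$, it would therefore lie in $\widehat\Sigma_y$. By \eqref{vertical}, the secant from $y$ to $y'$ would then contradict \eqref{secants}.

Each $\Sigma_y$ has $(2k-2)$-dimensional measure at least $\La^{-14(k-1)}/K$. The coarea formula for $g$, together with \eqref{inclusion} and \eqref{distortion}, gives
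\[
\int_{\PP^1}\sum_{y\in Y\cap g^{-1}(a)}\|dg(y)\|^{-2}\,da\leq\La^KK^JV.
\]
By \eqref{vertical} and \eqref{secants}, the derivative of $g|_\Gamma$ at $y\in Y$ has norm at least $\La^{-0.1}\|dg(y)\|/K$. Changing variables on $\Gamma$, we get $\area(Y)\leq\La^KK^JV$. Since $\Gamma$ is parametrized with almost unit speed by a disc of radius $\La^{-2}$,
\[
\area(X\cap D_x)\leq\La^KK^JV\area(D_x).
\]

On each coordinate line in the direction $v$, Besicovitch's theorem gives a cover of the points of $X$ by discs $D_x$ with bounded overlap. By \eqref{backward} and $\tau\geq n/3$, these discs have diameter at most $\La^{-0.3n}$. Let $h_n(x)$ be the maximum of $h$ on the closed ball of that radius about $x$, and let $H_n=\int h_n\,d\vol$. Then $H_n\to1$. Summing over the discs and integrating over the lines gives $\pr(X)\leq H_n\La^KK^JV$. Summing over the sets $X$ proves the lemma.
\end{proof}

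\begin{proof}[Proof of \eqref{recurrence}]
Put $l_0=\lceil8/\beta\rceil$ and $c_0=\sigma\eps/2$. For $j\geq1$, let
\begin{align*}
p_n(j)&=\pr\big(\Good(n,l_0j)\cap\{x_{n-j}\in\Bad_j\}\big),\\
q_n(j)&=\pr\big(\Good(n,l_0j)\cap\{\Delta(x_n)\leq\La^{-j}\}\big),
\end{align*}
with $p_n(j)=0$ for $j>n$. The function $\|d(\pi\circ f^j)\|$ is $(K\La)^{2j}$-Lipschitz on $U$, and $\Delta$ is $K\La$-Lipschitz. Also $b^{(l_0j-j)/2}\leq\La^{-3j}$. So if $n\geq3l_0j$, Lemma \ref{lemcomparison} applies with $J=l_0j$ to the pair $\Bad_j\subseteq\Bad_j^+$ at time $n-j$, and to the pair $\{\Delta\leq\La^{-j}\}\subseteq\{\Delta\leq2\La^{-j}\}$ at time $n$. We bound $V$ by Proposition \ref{propvolume}. If $n<3l_0j$, we use that proposition directly. In both cases the factors $K^j$ are absorbed by $\La^{c_0j}$, and we find
\[
p_n(j),\,q_n(j)\leq\begin{cases}H_n\La^{K-c_0j}&\text{if }n\geq3l_0j,\\ \|h\|_\infty\La^{-c_0j}&\text{if }n<3l_0j.\end{cases}
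\]

If $x\notin\Good(n,l_0r)$, let $j$ be the largest index with $x_{n-j}\in\Bad_j$. Then $j\geq r$ and $x\in\Good(n,l_0j)$. Therefore
\[
\pr(\Delta(x_n)\leq\La^{-r})\leq q_n(r)+\sum_{j\geq r}p_n(j).
\]
It follows that for some integer $r_0$, independent of $d$ and $h$,
\[
\limsup_{n\to\infty}\sum_{r\geq r_0}\pr(\Delta(x_n)\leq\La^{-r})\leq\sum_{j\geq r_0}(j+1)\La^{K-c_0j}\leq\frac1\La,
\]
and that the sum on the left is finite for each $n$. By \eqref{frequency} and Jensen's inequality,
\[
\limsup_{n\to\infty}\frac1n\int S_n\,d\pr\leq\frac{\ln K}{\ln(1/b)}.
\]
Since $\varrho\leq(r_0+1)\one_{\{\Delta\leq\sqrt b\}}+\sum_{r\geq r_0}\one_{\{\Delta\leq\La^{-r}\}}$, these two bounds give \eqref{recurrence}.
\end{proof}

\section{Proof of Theorem \ref{thmLY}}\label{secLY}

By \eqref{localform}, the derivative of $f$ with respect to $(\zeta,u,t)$ is the product of a bounded matrix, whose determinant has size $\asymp\Delta$, and the matrix $\operatorname{diag}(1,b,\dots,b,b^2)$. Hence its inverse has norm at most $K/(b^2\Delta)$, and so does $Df^{-1}$.

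For $r\geq1$, on the support of $\chi_rg$ the quantities $|\det Df|^{-1}$, $\|Df^{-1}\|$, $|\nabla\ln\Delta|$ and $|\nabla\chi_r|$ are all at most $\La^{Kr}$. Each point has at most $(md)^k$ preimages. Differentiating the formula for $L(\chi_rg)$, applying the Cauchy--Schwarz inequality and changing variables gives \eqref{LYr}.

For \eqref{LY0}, put $\mathcal K=\{x\in\overline U:\Delta(x)\geq\sqrt b/2\}$.

\begin{lemma}\label{lemvirtual}
For every $y\in U$ and every unit covector $\eta$ at $y$,
\[
\sum_{x\in\mathcal K\cap f^{-1}(y)}\frac1{|\det Df(x)|^2\,\|\eta\circ Df(x)\|^2}\leq Kb^5.
\]
\end{lemma}

\begin{proof}
Let $x\in\mathcal K\cap f^{-1}(y)$. The bound on the inverse derivative gives $\|\eta\circ Df(x)\|\geq b^3$. Together with Lemma \ref{lemlocal}(a), it shows that $f$ is injective on the ball of radius $b^4$ about $x$ in the coordinates $(\zeta,w)$.

Put $r=b^{k+6}$. The $(\zeta,w)$-balls of radius $r$ about the points of $\mathcal K\cap f^{-1}(y)$ are therefore disjoint. Each has volume $\asymp r^{2k}/\La^2$ and is mapped within $Kr$ of $y$. Extend $\eta$ as a constant covector in the chart at $\pi(y)$. If $\theta\geq r$ and $\|\eta\circ Df\|\leq\theta\La$ at the center of one of these balls, then $\|\eta\circ Df\|\leq K\theta\La$ on the whole ball. By Lemma \ref{lemlocal}(c), there are at most $K\La^2\theta^2$ such centers.

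We use this with $\theta=r$ and with $\theta=K_1$. Since $|\det Df|^2\geq\La^2b^{2k+1}/4$ on $\mathcal K$, the sum is at most
\[
Kb^{-2k-1}\big(r^2b^{-6}+(r\La)^{-2}\big)=K\big(b^5+\La^{-2}b^{-4k-13}\big)\leq Kb^5.\qedhere
\]
\end{proof}

The lemma also holds for real covectors, since these are the real parts of complex ones.

Each $y\in\overline U_{1/2}$ has a neighborhood $O_y$ such that $\mathcal K\cap f^{-1}(O_y)$ is covered by the disjoint images of the local inverses $f_x^{-1}:O_y\to\PP^k$, for $x\in\mathcal K\cap f^{-1}(y)$. Work in charts at $\pi(x)$ and $\pi(y)$, and put $A_x=Df(x)$ and $J_x=|\det Df(x)|^2$. After shrinking $O_y$, we have
\[
\|Df^{-1}A_x\|\leq2,\qquad |\det Df|^2\geq J_x/2
\]
on each $f_x^{-1}(O_y)$. Choose finitely many smooth functions $\vartheta$, each supported in some $O_y$, with $\sum\vartheta^2=1$ on $\overline U_{1/2}$.

Fix one of them, and write $\vartheta L(\chi_0g)=\sum_xg_x$, where
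\[
g_x=\vartheta\cdot\big(\chi_0g\,|\det Df|^{-2}\big)\circ f_x^{-1}.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lemvirtual}, the Fourier transforms satisfy
\[
|\eta|^2\Big|\sum_x\widehat g_x(\eta)\Big|^2\leq Kb^5\sum_xJ_x|\eta\circ A_x|^2|\widehat g_x(\eta)|^2.
\]
Plancherel's theorem and a change of variables now give
\[
\|\nabla(\vartheta L(\chi_0g))\|_2^2\leq Kb^5\sum_xJ_x\int|dg_x\circ A_x|^2
\leq Kb^5\int(\vartheta\circ f)^2|\nabla g|^2+C_f\|g\|_2^2.
\]
The last term collects the derivatives which do not fall on $g$. We also have $\|L(\chi_0g)\|_2\leq C_f\|g\|_2$. Summing over $\vartheta$, we get
\[
\|L(\chi_0g)\|_{H^1}^2\leq Kb^5\|g\|_{H^1}^2+C_f\|g\|_2^2.
\]
By Rellich's theorem, for each $\delta>0$ there is $C_\delta$ such that $\|g\|_2\leq\delta\|g\|_{H^1}+C_\delta\|g\|_1$. This gives \eqref{LY0}.\qed

\section{Proof of Theorem \ref{thmframes}}

In this section, constants are independent of $d$ but may depend on the parameters already chosen.

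Fix a maximal $1/\La$-separated set $\{[Z_i]\}$ in $\PP^1$, with $|Z_i|=1$. A \emph{random polynomial} of degree $n$, where $d\leq n\leq Kd$, is a sum
\[
R(Z)=\sum_ic_i\langle Z,Z_i\rangle^n,
\]
where the $c_i$ are independent and uniformly distributed in $\DD_1$. Vector valued random polynomials have independent components.

At a point whose distance from $[Z_i]$ is $\rho$, the $i$th term and its first two derivatives are $O(e^{-\La^2\rho^2/K})$. In particular $\|R\|\leq K$. Moreover, the jet $(R,R',R'')(Z)$ has a density bounded by $K$. To see this, take three points $[Z_i]$ within $K/\La$ of $[Z]$. The jets of the corresponding functions $\langle\cdot,Z_i\rangle^n$ have the form $\alpha_i(1,\lambda_i,(1-1/n)\lambda_i^2)$, where $|\alpha_i|\asymp1$ and the $\lambda_i$ are $1/K$-separated. Their determinant is therefore bounded below.

\begin{lemma}\label{lemLLL}
Let $R$ be a finite collection of independent random polynomials. Suppose that to each realization there corresponds a function $\Phi_R:\PP^1\to[0,\infty)$ such that:
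\begin{enumerate}[\upshape(i)]
\item $\Phi_R$ is $K\La$-Lipschitz;
\item for each $a$, $\Phi_R(a)$ is a $K$-Lipschitz function of $(R,R',R'')(a)$;
\item for all $a$ and $\eta>0$, the probability that $\Phi_R(a)\leq\eta$ is at most $K\eta^3$.
\end{enumerate}
Then there is $\eta>0$, independent of $d$, such that $\Phi_R\geq\eta$ everywhere for some realization.
\end{lemma}

\begin{proof}
Let $\eta$ be small, and let $a$ range over a maximal $\eta/\La$-separated set. Let $R^a$ be obtained from $R$ by deleting the terms with $\dist([Z_i],a)>\La^{-1}\ln(1/\eta)$. Then $|\Phi_R(a)-\Phi_{R^a}(a)|\leq\eta$.

Consider the events $\{\Phi_{R^a}(a)\leq(K+2)\eta\}$, with $K$ as in (i). Each has probability $O(\eta^3)$, and each is mutually independent of all but $O(\eta^{-2}\ln^2(1/\eta))$ of the others. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} says that events of probability at most $p$, each mutually independent of all but $q$ others, can all be avoided if $ep(q+1)\leq1$. This applies for small $\eta$. If none of the events occurs, then $\Phi_R\geq\eta$ everywhere.
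\end{proof}

For $v_1,v_2,v_3\in\C^2\oplus\C^{k-1}$, let $[v_1,v_2,v_3]\in\C^{k-1}$ be the vector whose $l$th entry is the $3\times3$ minor of $(v_1,v_2,v_3)$ in the coordinates $Z_0,Z_1,W_l$. Expanding the determinant shows that
\begin{equation}\label{bracket}
\det\big(v_1,v_2,v_3,(0,Y_1),\dots,(0,Y_{k-2})\big)=\det\big([v_1,v_2,v_3],Y_1,\dots,Y_{k-2}\big).
\end{equation}
Let $M_i$ be the $i$th column of $M$. To obtain (F2), we will make $[F_0,F_0',n_1]$ close to $M_1(F_0^h)$.

\medskip
\emph{Step 1: a base map.}
Let $p$ and $\delta$ be $\C^2$-valued random polynomials of degrees $d$ and $d+2$. Write $\wedge$ for the determinant in $\C^2$, and let $\omega=p\wedge p'$. This is a polynomial of degree $2d-2$, and $\omega'=p\wedge p''$. Put
\[
\Phi=\min\big(|p|,\ |\omega|+|\omega'|,\ |\omega|+|p\wedge\delta|\big).
\]
Since the jets are bounded and have bounded density, the probability that $\Phi(a)\leq\eta$ is at most
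\[
K\int_{\{p\in\C^2:\,|p|\leq K\}}\min(1,\eta^4/|p|^4)\leq K\eta^3.
\]
By Lemma \ref{lemLLL}, we can fix $p$ and $\delta$ with $\Phi\geq1/K$. By Lemma \ref{lempoly}(d), the zeros of $\omega$ are $1/(K\La)$-separated. So far the constants are absolute.

\medskip
\emph{Step 2: the choice of $m$.}
Choose a unit representative $c$ for each zero of $\omega$, and consider the polynomials
\[
\langle Z,c\rangle^{md}\qquad\text{and}\qquad\sqrt{md}\,\langle Z,c^\perp\rangle\langle Z,c\rangle^{md-1}.
\]
Their jets $(S,S'/\sqrt m)$ at $c$ are $(1,0)$ and $(0,1)$. At distance $\rho$ from $[c]$, these jets are $O(e^{-m\La^2\rho^2/4})$ with an absolute constant. Fix $m\geq3$ so large that the matrix of all these jets at the zeros of $\omega$ is within $1/2$ of the identity, as an operator on $\ell^\infty$. By Step 1, $m$ can be chosen independently of $d$. Then any bounded values of $(S(c),S'(c))$ are attained by a polynomial $S$ of degree $md$ with bounded norm.

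\medskip
\emph{Step 3: a fixed curve.}
Let $j,q:\C^2\to\C^2\oplus\C^{k-1}$ be the homogeneous polynomial maps of degrees $m$ and $m+2$ given by
\begin{align*}
j(1,t)&=\Big(1,\ t^m;\ \frac{t+t^{m-1}}{10},\ 0,\dots,0\Big),\\
q(1,t)&=\Big(10\big((m-1)t^4-t^{m+2}\big),\ 10\big((m-1)t^{m-2}-1\big);\\
&\hspace{3cm}\frac{(m-1)^2}m(t^{m-3}+t^5),\ \frac tm,\ 0,\dots,0\Big).
\end{align*}
Expanding along $q$, the first entry of $[j,dj/dt,q]$ is
\[
\big(t^{3m}-(m-1)^2t^{m+4}\big)+\big(1-(m-1)^2t^{2m-4}\big)+(m-1)^2(t^{2m-4}+t^{m+4})=1+t^{3m}.
\]
The second entry is $t^m$, and the others vanish. Thus $[j,dj/dt,q]=M_1(1,t^m)$. Put
\[
\Theta(v)=\frac1m[\partial_0j(p),\partial_1j(p),v],\qquad P=(p_0^m,p_1^m).
\]
By homogeneity,
\begin{equation}\label{identity}
\Theta(q(p))=M_1(P).
\end{equation}

\medskip
\emph{Step 4: conditions \textup{(F1)} and \textup{(F2)}.}
By Step 2, there is a $\C^{k+1}$-valued polynomial $S$ of degree $md$, with $\|S\|\leq K$, such that at every zero $c$ of $\omega$,
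\[
S(c)=0,\qquad S'(c)=-\frac{q(p(c))}{(p\wedge\delta)(c)}.
\]
By Lemma \ref{lempoly}(c), $Y=m(p'\wedge\delta)S-(p\wedge\delta)S'$ is a polynomial of degree $(m+2)d$. It agrees with $q(p)$ at the zeros of $\omega$. By Lemma \ref{lempoly}(d),
\[
\nu=(q(p)-Y)/\omega
\]
is a polynomial of degree $md+2$ with $\|\nu\|\leq K$. For a small constant $\eps_0>0$, define
\[
F_0=j(p)+\eps_0S,\qquad n_1=\eps_0^{-1}Dj(p)\delta+\nu,\qquad n_i=(0,M_i(P))\quad(2\leq i\leq k-2).
\]
We have $j(p)=Dj(p)p/m$ and $j(p)'=Dj(p)p'$. Also, for $\xi_1,\xi_2\in\C^2$,
\[
[Dj(p)\xi_1,Dj(p)\xi_2,v]=m(\xi_1\wedge\xi_2)\Theta(v),
\]
and $\Theta$ vanishes on the image of $Dj(p)$. So in the expansion of $[F_0,F_0',n_1]$ in powers of $\eps_0$, the term in $\eps_0^{-1}$ vanishes, and
\[
[F_0,F_0',n_1]=\Theta\big(\omega\nu+m(p'\wedge\delta)S-(p\wedge\delta)S'\big)+O(\eps_0)=M_1(P)+O(\eps_0).
\]
The last equality follows from \eqref{identity} and the definition of $\nu$. The implied constant does not depend on $\eps_0$.

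Now $|P|\asymp1$, $F_0^h=P+O(\eps_0)$ and $|F_0^v|\leq|P|/5+O(\eps_0)$. By \eqref{bracket}, the determinant in (F2) has absolute value
\[
|\det(M(P),\ee([P]))|+O(\eps_0),
\]
and the main term is bounded below. Fix $\eps_0$ so small that (F1) and (F2) hold with a constant independent of $d$, and with $|F_0^v|\leq|F_0^h|/4$.

\medskip
\emph{Step 5: condition \textup{(F3)}.}
Let $G$ be a random polynomial of degree $md-k-1$. We have $\Det=\mu(G)$, where $\mu=\det(F_0,F_0',n_1,\dots,n_{k-2},\cdot)$ is a polynomial covector. By (F2), $|\mu|\geq1/K$. Since $\Det'=\mu'(G)+\mu(G')$, the pair $(\Det,\Det')$ has bounded density in $\C^2$ at each point. Lemma \ref{lemLLL}, applied to $\Phi=|\Det|+|\Det'|$, gives a polynomial $G$ satisfying (F3). We fix it.

\medskip
\emph{Step 6: conditions \textup{(F4)} and \textup{(F5)}.}
Replace $F_0$ and $G$ by $F_0+\eps_1R$ and $G+\eps_1\widetilde R$, where $R$ and $\widetilde R$ are independent random polynomials of the appropriate degrees, and keep the $n_i$. If the constant $\eps_1>0$ is small, then (F1)--(F3) hold for every realization, with a larger constant.

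Fix $y$, $\ell$, $r$ and $\theta$ as in (F4). For each $x\in U_2$, the pair $(F(x),F'(x))$ is bounded and has bounded density in $\C^{2k+2}$, as one sees by conditioning on $\widetilde R$. Let $\psi:[0,\infty)\to[0,1]$ be a Lipschitz function which equals $1$ on $[0,3]$ and $0$ on $[4,\infty)$, and put
\[
X=\int_{U_2}\psi\Big(\frac{\dist([F(x)],y)}r\Big)\,\psi\Big(\frac{|\ell(F'(x))|}\theta\Big)\,d\vol(x).
\]
The expectation of $X$ is at most $Kr^{2k}\theta^2$. There are $O(\La^2)$ random coefficients, and changing one of them changes $X$ by at most $K/(r\La^2)$.

McDiarmid's inequality \cite{Mc} says that a function of independent variables, which changes by at most $\rho_i$ when the $i$th variable is changed, exceeds its mean by $\lambda$ with probability at most $\exp(-2\lambda^2/\sum\rho_i^2)$. Take $\lambda=r^{2k}\theta^2\geq r^{2k+2}$, and recall that $r\geq b^{k+6}=\La^{-1/(4k+6)}$. We find that $X\leq Kr^{2k}\theta^2$, except with probability at most
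\[
\exp(-r^{4k+6}\La^2/K)\leq\exp(-\La/K).
\]
To obtain (F4), it suffices to have this bound for $(y,\ell)$ in a $1/\La$-net and for dyadic $r,\theta\leq K$. There are at most $\La^K$ such cases. So (F4) holds with probability tending to $1$ as $d\to\infty$.

Finally, the pair $(F_0(a),\Det(a))$ has bounded density in $\C^{k+2}$, as one sees by conditioning on $R$ and using (F2). Hence
\[
\int_{\PP^1}\psi\Big(\frac{\dist([F_0(a)],y)}r\Big)\,\psi\Big(\frac{|\Det(a)|}{\sqrt r}\Big)\,da
\]
has expectation at most $Kr^{2k+1}$. Changing one coefficient again changes it by at most $K/(r\La^2)$. The same argument, with $\lambda=r^{2k+1}$, shows that (F5) holds with probability tending to $1$. Thus for all large $d$ some realization is a $K_0$-frame, with $K_0$ independent of $d$.\qed

\end{document}
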